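\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\p{\partial}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\G{\mathcal G}
\def\X{\mathcal X}
\def\les{\lesssim}
\def\ges{\gtrsim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Inevitable blow-up for $3$-D compressible Euler flows of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blow-up for smooth, compactly supported perturbations of a non-vacuum constant state in three dimensions, with no smallness, symmetry or sign condition, up to one exceptional amplitude. For isentropic flow, each line of data through the constant state, in suitable variables, contains at most one other datum with a global smooth solution. With vorticity this exception can occur. There is no exception for spherically symmetric data of any size, or for irrotational data below a universal threshold. We also extend the small-data shock formation theorem of Klainerman, Wang, Yang and Yu, with its sharp time, to flows with vorticity and entropy.
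\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
In one space dimension a compactly supported sound wave cannot stay smooth. It is compressive somewhere, and compression ends in a gradient catastrophe; see \cite{Lax64} and, for large data, \cite{CPZ}. In three dimensions dispersion competes with this mechanism. The known results near a constant state fall into two groups.

\begin{enumerate}
\item[I.] \emph{Any size, with a sign condition.} Sideris \cite{Si85} proved breakdown for data which are, on average, compressed and outgoing near the edge of their support. He tests the conservation laws against solutions of the wave equation and uses the convexity of the pressure. See \cite{JZ,Si26} for later versions. The method needs the sign: it does not apply to a gas at rest with a density deficit.

\item[II.] \emph{Small data.} John \cite{J85} treated radial solutions of a model equation. Alinhac \cite{Al} removed the symmetry under a non-degeneracy condition. Christodoulou \cite{Ch} and Christodoulou--Miao \cite{CM} described shock formation geometrically, for compressive data; see also \cite{Sp}, and \cite{LS,BSV} for shocks with vorticity and entropy. Recently Klainerman, Wang, Yang and Yu \cite{KWYY} dispensed with compression and non-degeneracy for irrotational isentropic data, when the amplitude is below a threshold depending on the profile. They conjecture the same for the full Euler system, and announce work in progress by Q.~Wang on this question.
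\end{enumerate}

There are real obstructions outside these regimes. Rarefactive data can launch global exterior solutions \cite{Wa}. Data with a $1/r$ tail can be globally smooth \cite{ASY}. With vorticity there are compactly supported steady flows \cite{Ga,FF}.

In this paper we remove the smallness and the sign condition at the same time.

\subsection{Set-up}
We consider, with $\gamma>1$,
\begin{equation}\label{euler}
\begin{gathered}
\p_t\rho+\dv(\rho v)=0,\qquad \p_t(\rho v)+\dv(\rho v\otimes v)+\nabla p=0,\\
\p_ts+v\cdot\nabla s=0,\qquad p=\gamma^{-1}\rho^\gamma e^s .
\end{gathered}
\end{equation}
The constant state is $(\rho,v,s)=(1,0,0)$, with sound speed $1$. The flow is \emph{isentropic} where $s=0$. We set
\[
\beta=\tfrac{\gamma-1}2,\qquad \wp=1+\beta,\qquad n=\rho e^{s/\gamma},\qquad \varrho=\log n,\qquad \Phi=(\varrho,v),
\]
and write $x=r\omega$, $q=r-t$, $v_r=v\cdot\omega$.

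All data are smooth, have $\rho>0$, and equal the constant state for $r\ge1$. The solution then equals the constant state for $q\ge1$. Let $T$ be its lifespan as a smooth solution. We say that it \emph{blows up} if $T<\infty$. In that case $\|\nabla(\rho,v,s)\|_{L^\infty}$ is unbounded on $[0,T)$; see \cite{Ma}.

\subsection{The lifespan theorem for small irrotational data}
For a function $f(x,\omega)$ supported in $|x|\le1$, put
\begin{equation}\label{tau}
F(q,\omega)=-\frac1{4\pi}\p_q\int_{x\cdot\omega=q}f\,dS,\qquad \frac1{\tau_*}=\wp\max_{q,\omega}(-\p_qF).
\end{equation}
If $f=\varrho_0+\omega\cdot v_0$, then $F$ is the Friedlander radiation field of the free wave with data $(\varrho_0,-\dv v_0)$. That is, $r$ times this wave equals $F+O(1/t)$ for bounded $q$, together with its $(q,\omega)$-derivatives \cite[Section 6.2]{Ho}.

\begin{theorem}[\cite{KWYY}]\label{known}
Let the flow be isentropic, with $v=\nabla\phi$ and $(\phi,\p_t\phi)|_{t=0}=\ve(\phi_0,\phi_1)\not\equiv0$. Define $\tau_*$ with $f=-\phi_1+\omega\cdot\nabla\phi_0$. Then $\ve\log T_\ve\to\tau_*$ as $\ve\downarrow0$. The maximal development ends in a shock at a time $T_\ve^e\ge T_\ve$ with the same asymptotics.
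\end{theorem}
The lower bound on $T_\ve$ is due to John \cite{J87} and H\"ormander \cite{Ho}.

\subsection{Main theorem and strategy of the proof}
\begin{theorem}[Main Theorem]\label{main}
Let $\Psi_0=(\psi_0,u_0)\in C_c^\infty(\R^3;\R\times\R^3)$ be nonzero, scaled so that $\max\{|x|:x\in\operatorname{supp}\Psi_0\}=1$. Let $s_0\in C_c^\infty(\{|x|<1\})$ be arbitrary, for instance zero. Consider either of the following families of data, with $s=s_0$:
\begin{enumerate}
\item[(A)] $(\rho-1,\rho v)=\ve\Psi_0$, for all real $\ve$ with $1+\ve\psi_0>0$;
\item[(B)] $(\log\rho,v)=\ve\Psi_0$, for all real $\ve$, where $\curl u_0=0$.
\end{enumerate}
Then the solution blows up for every $\ve\ne0$, with at most one exception. In case (A) the exception occurs for some $\Psi_0$.
\end{theorem}

Every nontrivial isentropic datum lies on a line of type (A). Every irrotational one lies on a line of type (B), which consists of irrotational data. In the following classes there is no exception.

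\begin{theorem}\label{noexc}
A nontrivial isentropic solution blows up in each of these cases:
\begin{enumerate}
\item[(i)] it is spherically symmetric;
\item[(ii)] initially $v=0$ and $\rho-1$ does not change sign;
\item[(iii)] it is irrotational and $\|\Phi(0)\|_{C^{400}}\le\alpha_0$, where $\alpha_0>0$ depends only on $\gamma$.
\end{enumerate}
\end{theorem}

The case $\rho\ge1$ of (ii) is covered by Sideris' method. Our last result extends Theorem \ref{known} to the full system.

\begin{theorem}\label{small}
Let $\varrho_0,v_0,s_0$ be smooth and supported in the unit ball, with $(\varrho_0,v_0)\not\equiv0$. Define $\tau_*\in(0,\infty)$ by \eqref{tau}, with
\[
\begin{cases}
j=1,\quad f=\varrho_0+\omega\cdot v_0&\text{if }(\varrho_0,\dv v_0)\not\equiv0,\\
j=2,\quad f=(\omega\cdot v_0)^2&\text{otherwise.}
\end{cases}
\]
Take data $(\varrho,v,s)=\ve(\varrho_0,v_0,s_0)+O(\ve^{j+1})$, with the error measured in every $C^N$. Then
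\[
\limsup_{\ve\downarrow0}\ve^j\log T_\ve\le\tau_*.
\]
Moreover, for small $\ve>0$ the exterior development $D^+$ of Section \ref{shock} ends in a shock at a finite time $T^e_\ve$, and $\ve^j\log T^e_\ve\to\tau_*$. In $D^+$ the solution $\Phi$ is bounded and $\nabla\Phi$ is unbounded.
\end{theorem}

The hypothesis $(\varrho_0,v_0)\not\equiv0$ is needed, since data with $\Phi=0$ are steady.

\begin{remark}
We fall short of the statement that \emph{every} nontrivial irrotational isentropic perturbation blows up: we cannot exclude the one exceptional amplitude in (B) in general. For large data we do not identify the singularity, and mechanisms other than shocks exist \cite{MRRS}. In Theorem \ref{small} we do not claim that the shock is the first singularity.
\end{remark}

\subsubsection{Strategy of the proof}
\subsubsection*{Step 1: The edge of the support} A smooth solution of any size is small near the edge of its support. We follow this part to a late time $t_1$, when it is an outgoing wave $U_0(q,\omega)/r$. It then evolves by Burgers' equation in the variable $\log t$, as in \cite{J87,Ho}.

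\subsubsection*{Step 2: Compression is impossible} We do not follow the solution into a shock. Instead we show that every smooth solution, however large behind the front, obeys the inequality in the Hopf--Lax formula \cite{Lax57}. The proof localizes Sideris' convexity argument. A focusing characteristic violates the inequality \emph{before} it focuses, while it is still under control.

\subsubsection*{Step 3: Rarefaction is impossible} A profile without compression spreads out, and its energy grows like $\log t$. This contradicts the conservation of energy. So a global solution radiates almost nothing from its edge.

\subsubsection*{Step 4: One amplitude at most} The radiation from the edge is a term linear in $\ve$ plus a quadratic term, the sound generated by Lighthill's stress tensor \cite{Li}. We measure it by half-space averages like those of \cite{Si26}. The quadratic term is strictly positive, so the two cancel for at most one $\ve\neq0$.

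\subsection{Organization of the paper}
Section \ref{prelim} constructs the profile $U_0$. Section \ref{burgers} proves the Burgers approximation and the Hopf--Lax inequality. Section \ref{comp} carries out Steps 2 and 3. Section \ref{pmain} proves Theorem \ref{main}, and Section \ref{others} proves Theorems \ref{noexc} and \ref{small}. The theory of \cite{CM} is used only in Section \ref{shock}.

\section{Preliminary control of the solutions}\label{prelim}
\subsection{Conservation laws}
Put
\[
\sigma=\rho-1,\quad m=\rho v,\quad b=\rho-n,\quad \Pi(n)=\gamma^{-1}(n^\gamma-1)-(n-1).
\]
The function $\Pi$ is convex, $\Pi(n)\ges\min(|n-1|,|n-1|^2)$, and $\Pi(n)=\beta(n-1)^2+O(|n-1|^3)$ near $n=1$. The ratio $b/\rho<1$ is a function of $s$. Hence $b$ and $b_+=\max(b,0)$ satisfy the continuity equation, and $\int|b|$ is conserved. So is the energy $\int(\frac12\rho|v|^2+\frac1{\gamma-1}\Pi(n))$. Thus a smooth solution satisfies
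\begin{equation}\label{E}
\int\big(\rho|v|^2+\Pi(n)+|b|\big)\,dx\le E
\end{equation}
with $E$ independent of time. The first two equations of \eqref{euler} read
\[
\p_t\sigma+\dv m=0,\quad \p_tm+\nabla\sigma+\dv\T=0,\qquad \T=\rho v\otimes v+(\Pi(n)-b)\,\mathrm{Id}.
\]
With $\Box=\p_t^2-\Delta$, integration by parts gives, for a test function $z(t,x)$,
\begin{equation}\label{test}
\frac d{dt}\int(-\sigma\,\p_tz+m\cdot\nabla z)\,dx=\int(-\sigma\,\Box z+\T:\nabla^2z)\,dx .
\end{equation}

\subsection{The exterior solution}
For isentropic flow let $c=\rho^\beta=1+\beta\theta$ and $W=(\theta,v)$. The equations become
\[
\p_t\theta+v\cdot\nabla\theta+(1+\beta\theta)\dv v=0,\qquad \p_tv+v\cdot\nabla v+(1+\beta\theta)\nabla\theta=0.
\]
This is a symmetric hyperbolic system $\mathcal LW+B(W,\nabla W)=0$, where $B$ is bilinear and $\mathcal LW=(\p_t\theta+\dv v,\ \p_tv+\nabla\theta)$. As in \cite{Kl} we commute with vector fields. Here $Z$ denotes a spatial derivative $\p_i$ or a rotation $\Omega$, acting by Lie derivative. These commute with $\mathcal L$ and act on $B$ by the Leibniz rule.

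The boundary of a region $\{\mathsf F\ge0\}$ is \emph{spacelike} if $-\p_t\mathsf F>v\cdot\nabla\mathsf F+c|\nabla\mathsf F|$ on it. We use three standard facts about such regions \cite{Ma}. The boundary terms in energy estimates have the good sign. The solution continues as long as $W$ is small and $\nabla W$ is bounded. Any other smooth solution of \eqref{euler} with the same data agrees with it there.

From now on $a>0$ is a small parameter, and
\[
t_1=\exp\big((\log a)^2\big).
\]
So $1/t_1$ is smaller than every power of $a$, while $\log t_1$ is smaller than every negative power.

\begin{lemma}\label{lin}
Let $0\le t_0\le20$, $q_{\rm in}\ge-5$, $t_0+q_{\rm in}\ge\frac12$ and $q_0=q_{\rm in}+a^{1/2}\le1$. Let $W(t_0)$ be smooth isentropic data on $\{q\ge q_{\rm in}\}$, vanishing for $q\ge1$, with
\[
\|W(t_0)\|_{C^{30}}\le\alpha\le a^{3/4}.
\]
Let $W^{\rm lin}$ solve $\mathcal LW^{\rm lin}=0$ with the same data. If $a$ is small, depending only on $\gamma$, then the solution exists in $\X=\{t_0\le t\le t_1,\ q\ge q_0\}$ and agrees there with any smooth solution having these data. For $|I|\le25$,
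\begin{equation}\label{linest}
|Z^IW|+|Z^IW^{\rm lin}|\les\frac\alpha r,\qquad |Z^I(W-W^{\rm lin})|\les\frac{\alpha^2\log t_1}{r}.
\end{equation}
There is a function $V_0(q,\omega)$, vanishing for $q\ge1$, such that with $U_0=\p_qV_0$ we have on $\{t=t_1,\ q\ge q_0\}$
\begin{equation}\label{prof}
v=\nabla(V_0/r),\qquad \|V_0\|_{C^{20}}\le1,\qquad |Z^I(\theta-U_0/r)|\le t_1^{-2}\quad(|I|\le20).
\end{equation}
\end{lemma}

\begin{proof}
We work in the region $q\ge q_{\rm in}+M\alpha\log\frac{1+t}{1+t_0}$, $t\le t_1$, with $M$ a large constant. It contains $\X$, and $r\approx1+t$ on the support of $W$ there. Assume as a bootstrap that $\sum_{|I|\le30}\|Z^IW\|_{L^2}\le C_0\alpha$. The Sobolev inequality $r|f|\les\sum_{|I|\le3}\|Z^If\|_{L^2}$ holds outside any ball of radius at least $\frac12$. It gives $|Z^IW|\les\alpha/r$ for $|I|\le27$. Hence the boundary is spacelike if $M$ is large. The energy grows at most by the factor $\exp(C\alpha\log t_1)=1+o(1)$, which closes the bootstrap. The same energy estimate for $W^{\rm lin}$, and for $\mathcal L(W-W^{\rm lin})=-B(W,\nabla W)$, gives \eqref{linest}.

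Start at a point with $t=t_1$ and $q\ge q_0$, and go backwards along the particle path or along the ray $r+t=\text{const}$. Both curves stay in $\X$ and reach $q=1$ within time $12$. So the vorticity vanishes at that point, and $v=\nabla\phi$ with $\phi=-\int_r^\infty v_r\,dr'$. Put $V_0=r\phi$. Then $\|V_0\|_{C^{25}}\les\alpha$ and $U_0/r=v_r+V_0/r^2$. Finally,
\begin{equation}\label{incoming}
(\p_t-\p_r)(\theta-v_r)=\p_rv_r-\dv v+\text{terms bilinear in }W,\nabla W .
\end{equation}
Here $\p_rv_r-\dv v$ is $r^{-1}$ times a combination of $v$ and $\Omega v$. So the right side, with up to $20$ derivatives $\p_r,\Omega$, is $O(\alpha t^{-2})$. Integrating along the ray proves \eqref{prof}.
\end{proof}

\section{Burgers dynamics in the exterior region}\label{burgers}
In Sections \ref{burgers} and \ref{comp} we assume \eqref{prof}, with $-5\le q_0\le1$. Exponents $k\ge1$ are fixed as $a\to0$. The letter $P$ denotes a quantity bounded by $a^{-C}$, where $C$ depends only on $\gamma$, $E$ and the fixed exponents. The required smallness of $a$ depends only on these and on the constant $\nu$ in Proposition \ref{compression}. Note that $P/t_1$ is smaller than every power of $a$. We set
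\[
\tau=\log(t/t_1),\qquad X(\tau,y,\omega)=y+\wp\tau U_0(y,\omega).
\]

\subsection{Approximation before focusing}
Suppose that $q_1\ge q_0$ and
\begin{equation}\label{hyp}
a^k\le\eta\le\tfrac12,\qquad \eta\le\bar\tau\le\eta^{-1},\qquad 1+\wp\bar\tau\,\p_qU_0\ge\eta\quad\text{for }q\ge q_1 .
\end{equation}
Then $\p_yX\ge\eta$ for $\tau\le\bar\tau$ and $y\ge q_1$. Define $V(\tau,q,\omega)$ and $U=\p_qV$ by
\begin{equation}\label{char}
V(\tau,X,\omega)=V_0(y,\omega)+\tfrac12\wp\tau U_0(y,\omega)^2,\qquad U(\tau,X,\omega)=U_0(y,\omega).
\end{equation}
Then $U_\tau+\wp UU_q=0$, and the derivatives of $V$ of order at most $15$ are $O(P)$. Put
\[
Q(\tau,\omega)=X(\tau,q_1+\eta^2\tau,\omega),\qquad \G=\{0\le\tau\le\bar\tau,\ q\ge Q(\tau,\omega)\}.
\]
The region $\G$ contains every characteristic with $y\ge q_1+\eta$.

\begin{lemma}\label{approx}
Assume \eqref{hyp}. For small $a$, the data at $t_1$ launch a smooth isentropic solution in $\G$. The boundary $q=Q$ is spacelike, and
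\begin{equation}\label{app}
\big|W-r^{-1}U\,(1,\omega)\big|\le\frac{P}{t\,t_1}\qquad\text{in }\G .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=V/r$ and $h=-\p_t\phi-\frac12|\nabla\phi|^2$. Define $\bar W=(\bar\theta,\nabla\phi)$ by $\bar\theta+\frac12\beta\bar\theta^2=h$, with $\bar\theta$ small. Then $\bar W$ solves the velocity equation exactly. Its residual in the equation for $\theta$, multiplied by $1+\beta\bar\theta$, is
\[
-\Box\phi-2\nabla\phi\cdot\nabla\p_t\phi-2\beta\,\p_t\phi\,\Delta\phi+O(Pt^{-3})=\frac2{t^2}(U_\tau+\wp UU_q)+O(Pt^{-3}).
\]
So the residual $\mathcal R$ is $O(Pt^{-3})$, and the same holds for $Z^I\mathcal R$ with $|I|\le9$. It is supported in $|q|\le P$, so $\|Z^I\mathcal R\|_{L^2}\le Pt^{-2}$. We also have $\bar W=r^{-1}U(1,\omega)+O(Pt^{-2})$ and
\[
|Z^I\bar W|\le P/t\quad(|I|\le10),\qquad |\nabla\bar W|\les t^{-1}|U_q|+Pt^{-2}.
\]

The difference $w=W-\bar W$ satisfies
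\[
\mathcal Lw+B(W,\nabla w)=-B(w,\nabla\bar W)-\mathcal R.
\]
Write $Z^I$ with the $\p_i$ to the left of the rotations. Let $\langle I\rangle$ count each $\p_i$ once and each rotation twice, and put
\[
e_i(t)^2=\sum_{\langle I\rangle\le i}\|Z^Iw\|_{L^2(q\ge Q)}^2\quad(0\le i\le9),\qquad e_{-1}=0.
\]
By \eqref{prof}, $e_9(t_1)\le P/t_1$. Assume as a bootstrap that $e_9\le t_1^{-1/2}$. Flattening the boundary and using $H^2\subset L^\infty$ in the variables $(q,\omega)$ gives
\[
|Z^Iw|\le Pe_9/t\qquad(\langle I\rangle\le5).
\]

We have $Q_\tau\ge\wp U+\eta^3$. For $\mathsf F=q-Q$ this yields, on the boundary,
\[
-\p_t\mathsf F-v\cdot\nabla\mathsf F-c|\nabla\mathsf F|\ge t^{-1}\big(\eta^3-Pt_1^{-1/2}\big)>0 .
\]
So the boundary is spacelike.

Now commute with $Z^I$, where $\langle I\rangle\le i$. The new terms linear in $w$ are
\[
B(Z^J\bar W,\nabla Z^{J'}w)\quad(J\ne0),\qquad B(Z^Jw,\nabla Z^{J'}\bar W),
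\]
with $\langle J\rangle+\langle J'\rangle=\langle I\rangle$. In each of them, either the coefficient is $\nabla\bar W$, or the derivative of $w$ has weight at most $i-1$. In each quadratic term one factor has weight at most $5$. Therefore
\[
e_i'\les\big(t^{-1}\|U_q\|_{L^\infty}+Pt^{-2}\big)e_i+Pt^{-1}(e_{i-1}+e_9^2)+Pt^{-2}.
\]
From $U_q=\p_qU_0/(1+\wp\tau\p_qU_0)$ and \eqref{hyp},
\[
\|U_q\|_{L^\infty}\les\frac1{1+\tau}+\frac{1-\eta}{\bar\tau-(1-\eta)\tau},\qquad\text{so}\qquad \int_0^{\bar\tau}\|U_q\|_{L^\infty}d\tau\les\log\frac1\eta .
\]
The Gronwall factor is thus $O(P)$. Induction on $i$ gives $e_i\le P/t_1$. This closes the bootstrap and proves \eqref{app}.
\end{proof}

\subsection{The Hopf--Lax inequality}
For $\bar\tau\le P$, let $q_-$ be the minimum of $X(\tau,y,\omega)$ over $0\le\tau\le\bar\tau$, $y\ge q_0$ and $\omega\in\mathbb S^2$. We say that the flow \emph{survives until} $\bar\tau$ if \eqref{euler} has a smooth solution in $\{0\le\tau\le\bar\tau,\ q\ge q_-\}$ such that:
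\begin{itemize}
\item it equals the constant state for $q\ge1$;
\item it agrees with $W$ on $\{t=t_1,\ q\ge q_0\}$;
\item it satisfies \eqref{E}, with the integral taken over $q\ge q_-$.
\end{itemize}
This solution need not be small or isentropic outside $\G$. A smooth solution on $[0,T)\times\R^3$ survives until $\bar\tau$ whenever $t_1e^{\bar\tau}<T$.

\begin{lemma}\label{HL}
Assume \eqref{hyp}, and suppose that the flow survives until $\bar\tau$. Let $q_0\le y\le2$, and let $\bar q=X(\bar\tau,y',\omega_*)$ with $q_1+2\eta\le y'\le2$. For every fixed $k'$ and small $a$,
\begin{equation}\label{hl}
V(\bar\tau,\bar q,\omega_*)\le V_0(y,\omega_*)+\frac{(\bar q-y)^2}{2\wp\bar\tau}+a^{k'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=(\bar q-y)/\bar\tau$, and let $\ell$ be a large fixed power of $a$. Take $\chi\ge0$ on $\mathbb S^2$, supported within distance $\ell$ of $\omega_*$, with $\int\chi=1$. Take $G$ smooth and convex, with $G=0$ on $(-\infty,0]$ and $G'=1$ on $[\ell,\infty)$. We may assume that their first three derivatives are $O(P)$. Put
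\[
z=r^{-1}\chi(\omega)G(q-y-\lambda\tau),\quad \zeta=\chi(\omega)G'(q-y-\lambda\tau),\quad J=\frac12\int\frac\zeta r(\sigma+m_r)\,dx,
\]
where $m_r=m\cdot\omega$. Then $\zeta_q\ge0$, and $z,\zeta$ vanish for $q\le q_-$. At $\tau=\bar\tau$ they are supported in $\G$, because $\bar q-Q(\bar\tau,\omega_*)\ge\eta^2$ and $\ell$ is small.

We first record three identities. The inequalities $|n-1|\les t^{-1}+t\,\Pi(n)$ and $|m|\le\rho/t+t\rho|v|^2$, together with \eqref{E}, give
\begin{equation}\label{L1}
\int_{q\ge q_-}(|\sigma|+|m|)\le Pt,\qquad \int_{q\ge q_-}(|\T|+b_+|v|)\les E .
\end{equation}
For $|q|\le P$ we compute
\begin{gather*}
-\p_tz=\frac\zeta r+O(Pt^{-2}),\qquad \nabla z=\frac\zeta r\omega+O(Pt^{-2}),\\
\nabla^2z=\frac{\zeta_q}r\omega\otimes\omega+O(Pt^{-2}),\qquad \Box z=\frac{2\lambda\zeta_q}{rt}+O(Pt^{-3}).
\end{gather*}
Write $\iint$ for the integral over $0\le\tau\le\bar\tau$ with respect to the nonnegative measure $r^{-1}\zeta_q\,dx\,dt$. Then \eqref{test} and \eqref{L1} give
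\begin{equation}\label{i1}
2J(\bar\tau)-2J(0)=\iint\Big(\rho v_r^2+\Pi(n)-b-\frac{2\lambda}t\sigma\Big)+O(P/t_1).
\end{equation}
Test the mass equation with $\zeta/(rt)$, and the continuity equation for $b_+$ with $\zeta/r$. The terms at the two end times are $O(P/t_1)$, so
\begin{equation}\label{i2}
\iint\frac{m_r-\sigma}t=O(P/t_1),\qquad \iint b_+(v_r-1)=O(P/t_1).
\end{equation}

Next we bound the integrand of \eqref{i1} from below. Put $\xi=\lambda/(\wp t)$. Expanding $\rho(v_r-\xi-b_+/\rho)^2\ge0$ and using $b_+\le\rho$, we find
\[
\rho v_r^2-b\ge2b_+(v_r-1)+2\xi m_r-\xi^2\rho-2\xi b_+ .
\]
Since $\Pi$ lies above its tangent at $1+\xi$, and $n-1=\sigma-b$,
\[
\Pi(n)\ge2\beta\xi\sigma-\beta\xi^2-C\big(|\xi||b|+\xi^2|\sigma|+|\xi|^3\big).
\]
Adding these, the integrand of \eqref{i1} is at least
\[
2b_+(v_r-1)+2\xi(m_r-\sigma)-\wp\xi^2-C\big(|\xi||b|+\xi^2|\sigma|+|\xi|^3\big).
\]
By \eqref{E}, \eqref{L1} and \eqref{i2}, all terms but $-\wp\xi^2$ contribute $O(P/t_1)$. Since $\int r^{-1}\zeta_q\,dx=t+O(P)$, we obtain
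\[
J(\bar\tau)\ge J(0)-\frac{\lambda^2\bar\tau}{2\wp}-\frac P{t_1}.
\]

At $\tau=0$ and $\tau=\bar\tau$, \eqref{prof} and \eqref{app} give
\[
J=\int\zeta U\,dq\,d\omega+O(P/t_1)=-\int\zeta_qV\,dq\,d\omega+O(P/t_1).
\]
The last integral is an average of $V$ over an $\ell$-neighborhood of $(y,\omega_*)$, respectively $(\bar q,\omega_*)$. The Lipschitz constant of $V$ does not depend on $\ell$. So \eqref{hl} follows if $\ell$ is a sufficiently high power of $a$.
\end{proof}

\section{Compression and rarefaction}\label{comp}
Define
\[
K(y)=\max\{-\wp\,\p_qU_0(q,\omega):q\ge y,\ \omega\in\mathbb S^2\}.
\]
This function is Lipschitz and nonincreasing, with $K\le\wp$ and $K(1)=0$.

\begin{proposition}\label{compression}
Fix $k\ge1$ and $0<\nu<1$. If $K_0=K(q_0+a^k)\ge a^k$ and $a$ is small, then the flow does not survive until $(1+\nu)/K_0$.
\end{proposition}

\begin{proof}
The function $K$ falls from $K_0$ to $K_0/(1+\nu)$ on an interval of length at most $6$. So there is a point $y_*>q_0+a^k$ at which $K$ is differentiable and
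\[
K(y_*)\ge\frac{K_0}{1+\nu},\qquad K'(y_*)\le-\kappa,\qquad \kappa=\frac{\nu K_0}{12}.
\]
Since $K'(y_*)<0$, the maximum defining $K(y_*)$ is attained at $q=y_*$, for some $\omega_*$. The function $-\wp\,\p_qU_0(\cdot,\omega_*)$ touches $K$ from below at $y_*$. Hence
\[
\wp\,\p_q^2U_0(y_*,\omega_*)\ge\kappa .
\]

Put $d=a^{k+1}$, $\eta=d^2$, $q_1=y_*$ and $\bar\tau=(1-\eta)/K(y_*)$. Then \eqref{hyp} holds with exponent $2k+2$, and $\bar\tau\le(1+\nu)/K_0$. Suppose that the flow survives until $\bar\tau$. Let $y'=y_*+2\eta$ and $\bar q=X(\bar\tau,y',\omega_*)$, and consider
\[
H(y)=V_0(y,\omega_*)+\frac{(\bar q-y)^2}{2\wp\bar\tau}.
\]
By \eqref{char}, $H(y')=V(\bar\tau,\bar q,\omega_*)$ and $H'(y')=0$. We also have $H''(y_*)=\eta/(\wp\bar\tau)$, $H'''(y_*)\ge\kappa/\wp$ and $|H'''|,|H''''|\le1$. Since $\kappa/d\to\infty$, Taylor's formula at $y'$ gives
\[
H(y'-d)\le H(y')+Cd^4-\frac\kappa{6\wp}d^3\le H(y')-d^4 .
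\]
As $y'-d\ge q_0$, this contradicts Lemma \ref{HL} with $k'=4k+5$.
\end{proof}

\begin{proposition}\label{silent}
Suppose that $W$ is the exterior part of a global smooth solution satisfying \eqref{E}. For every fixed $k\ge1$ and small $a$,
\[
|U_0|\le a^k\qquad\text{for }q\ge q_0+a^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $d=a^k$ and $q_1=q_0+d^{10}$. Proposition \ref{compression} gives $K(q_1)<d^{10}$. Integrating from $q=1$, we get $U_0\le6d^{10}$ for $q\ge q_1$.

Suppose that $U_0(y_1,\omega_1)<-d$ with $y_1\ge q_0+a^{1/2}$. Then $U_0(y_1,\omega)\le-d/2$ on a cap of area $\ges d^2$. Condition \eqref{hyp} holds with $\bar\tau=d^{-6}$ and $\eta=d^6$, and $y_1\ge q_1+\eta$. For $\omega$ in the cap,
\[
\int_{X(\bar\tau,y_1,\omega)}^1U^2\,dq=\int_{y_1}^1U_0^2\,(1+\wp\bar\tau\,\p_qU_0)\,dy\ge\frac{\wp\bar\tau}3|U_0(y_1,\omega)|^3\ges d^{-3}.
\]
By \eqref{app}, $\int\rho|v|^2dx\ges d^{-1}$ at $\tau=\bar\tau$. This contradicts \eqref{E} for small $a$.
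\end{proof}

\section{Proof of Theorem \ref{main}}\label{pmain}
Suppose that two different nonzero amplitudes $\ve,\ve'$ give global solutions. Constants may depend on these two solutions. For small $\delta>0$ put
\[
a=\sup_{r\ge1-\delta}|\Psi_0|>0 .
\]
Then $a=O(\delta^N)$ for every $N$, and $s_0=0$ for $r\ge1-\delta$. Interpolating between $L^\infty$ and $C^{600}$ on the exterior of the ball gives, uniformly in $\delta$,
\begin{equation}\label{interp}
\|\Psi_0\|_{C^{30}(r\ge1-\delta)}\les a^{0.95}.
\end{equation}
So Lemma \ref{lin} applies with $t_0=0$, $q_{\rm in}=1-\delta$ and $\alpha=Ca^{0.95}$. Let $\Psi=(\psi,u)$ solve $\mathcal L\Psi=0$ with data $\Psi_0$. In both families $W(0)=\ve\Psi_0+O(\alpha^2)$ in $C^{30}$ for $r\ge1-\delta$. Hence in $\X$
\begin{equation}\label{eps}
|\Psi|+|\p\Psi|\les\frac\alpha{1+t},\qquad |(\sigma,v)-\ve\Psi|\les\frac{\alpha^2\log t_1}{1+t}.
\end{equation}

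\subsection{The balance at the edge}
Fix a unit vector $\omega$, and write $x_1=x\cdot\omega$ and $u_1=u\cdot\omega$. Let
\[
g=(x_1-t-1+\delta-2a^{1/2})_+,\qquad \Lambda_t=\{x:g>0,\ r\le t+1\}.
\]
The cap $\Lambda_t$ lies in $\{q\ge q_0+a^{1/2}\}$ and has volume $O(1+t)$. For a function $f$ vanishing for $q\ge1$ put
\[
[f]=\int gf\,dx\Big|_{t=0},\qquad \langle f\rangle=\int_0^{t_1}\!\!\int_{\Lambda_t}f\,dx\,dt.
\]

Apply \eqref{test} with $z=g^2/2$, which is a $C^{1,1}$ free wave. Since $b=0$ in $\X$,
\[
\int g\,(\sigma+m\cdot\omega)\,dx\Big|_{t=t_1}=[\sigma+m\cdot\omega]+\big\langle\rho(v\cdot\omega)^2+\Pi(\rho)\big\rangle .
\]
By Proposition \ref{silent} and \eqref{prof}, the left side is $O(a^3)$. By \eqref{eps}, the last term equals $\ve^2D+O(\alpha^3\log^2t_1)$, where
\[
D=\langle u_1^2+\beta\psi^2\rangle .
\]
Put $A=D$ in case (A), and $A=D+[\frac12\psi^2+\psi u_1]$ in case (B). Expanding the data gives
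\begin{equation}\label{balance}
\ve\,[\psi+u_1]+\ve^2A=O(a^{2.8}).
\end{equation}
The same holds for $\ve'$. Eliminating the linear term, we conclude that
\begin{equation}\label{upper}
A=O(a^{2.8})\qquad\text{uniformly in }\omega .
\end{equation}

\subsection{Positivity of the quadratic term}
\begin{lemma}\label{pos}
In case (B), $A\ge c_0D-O(1/t_1)$, where $c_0>0$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
All relations in this proof hold up to $O(1/t_1)$. Free waves with fixed data in $C_c^\infty$ are $O(1/t)$. So a conservation law $\p_tf+\dv\mathbf j=0$ which is quadratic in such waves gives
\[
[f]=\langle f-\mathbf j\cdot\omega\rangle .
\]
Since $u$ is curl-free, $\psi$ and the components of $u$ are free waves. The density $\frac12(\psi^2+|u|^2)$ has flux $\psi u$. The density $\psi u_1$ has flux $u_1u+\frac12(\psi^2-|u|^2)\omega$. Hence
\begin{align}
\tfrac12[\psi^2+|u|^2]&=\big\langle\tfrac12(\psi^2+|u|^2)-\psi u_1\big\rangle,\label{en}\\
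[\psi u_1]&=\big\langle\psi u_1-u_1^2+\tfrac12(|u|^2-\psi^2)\big\rangle.\label{mo}
\end{align}
Adding them gives
\[
A=\Gamma+\beta\langle\psi^2\rangle,\qquad \Gamma=\langle|u|^2\rangle-\tfrac12[|u|^2].
\]

We claim that $\Gamma\ge0$. Let $y$ be a component of $u$. Let $Y$ be the free wave with data $(0,y(0))$, and put $L=\p_t+\p_{x_1}$. Apply \eqref{en} and \eqref{mo} to the pair $(-\p_tY,\nabla Y)$ and subtract. This gives $\langle(LY)^2\rangle=\frac12[y^2]$. The conserved density $y\,\p_tY-Y\p_ty$ gives $[y^2]=\langle yLY-YLy\rangle$. Also $\langle L(yY)\rangle=0$, because $Lg=0$ and $Y(0)=0$. Therefore
\[
[y^2]=2\langle yLY\rangle\le\langle y^2\rangle+\tfrac12[y^2].
\]
Summing over the components proves the claim.

By \eqref{en} and $-\psi u_1\le\psi^2+\frac14|u|^2$, we also have $\Gamma\ge\langle\frac14|u|^2-\frac32\psi^2\rangle$. Combine the two lower bounds with weights $1-\vartheta$ and $\vartheta=\min(1,\beta/3)$. We obtain $A\ge\frac\vartheta4\langle|u|^2\rangle+\frac\beta2\langle\psi^2\rangle$.
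\end{proof}

Choose $x_0=r_0\omega_0$ with $r_0\ge1-\delta$ and $|\Psi_0(x_0)|=a$. Put $d=a^{0.1}$ and
\begin{equation}\label{box}
\mathcal B=\{0\le t\le d,\ |x-(r_0+5d)\omega_0|\le d\}.
\end{equation}
By \eqref{interp} and \eqref{eps}, $|\Psi|\ge a-C\alpha d\ge a/2$ on $\mathcal B$. If $|\omega-\omega_0|\le d$, then $g\ge d$ on $\mathcal B$. For any vector $u$, the mean of $(u\cdot\omega)^2$ over this cap of directions is $\ges d^2|u|^2$. So for some $\omega$,
\[
D\ges d^2\cdot d^4\cdot a^2=a^{2.6}.
\]
Using Lemma \ref{pos} in case (B), we get $A\ges a^{2.6}$ in both cases. This contradicts \eqref{upper} as $\delta\to0$. So there is at most one exception.

\subsection{The exception}
The following example is contained in \cite{FF}. Gavrilov \cite{Ga} constructed a nonzero $\mathsf u\in C_c^\infty$ and a smooth $\mathsf p$, vanishing near infinity, with
\[
\mathsf u\cdot\nabla\mathsf u+\nabla\mathsf p=0,\qquad \dv\mathsf u=\mathsf u\cdot\nabla\mathsf p=0.
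\]
For small $\lambda\neq0$, the state $v=\lambda\mathsf u$, $\rho^{\gamma-1}=1+(\gamma-1)\lambda^2\mathsf p$, $s=0$ is a steady solution of \eqref{euler}. After scaling, take $\Psi_0=(\rho-1,\rho v)$. Then $\ve=1$ is exceptional in family (A). This completes the proof of Theorem \ref{main}. \qed

The example also shows that Theorem \ref{noexc}(iii) fails with vorticity.

\section{Proofs of Theorems \ref{noexc} and \ref{small}}\label{others}
\subsection{Proof of Theorem \ref{noexc}}
In each case suppose that the solution is global.

(i) Let $R(t)$ be the radius of the support of $W(t)$. It is positive by conservation of energy. It is $1$-Lipschitz by finite speed of propagation. Near the constant state the radial equations form a $2\times2$ system with speeds close to $\pm1$, so we may use $r$ as the evolution variable. Local uniqueness for this sideways problem gives
\[
R(t)\le\max_{|t'-t|\le h}R(t')-h\qquad\text{for }t>0\text{ and small }h.
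\]
Hence $R'=1$ on $[t,t+h]$, or $R'=-1$ on $[t-h,t]$. Since $R>0$, the first alternative occurs for some $t$. After a time translation and a scaling, $R(t)=1+t$ for $-h\le t\le0$.

Let $a=\sup_{r\ge1-\delta}|W(0)|>0$. Let $M$ be the supremum of $|W|$ on
\[
\{-h\le t\le0,\ 1-\delta\le q\le1,\ r+t\ge1-2h\}.
\]
On this set $|\nabla W|\les\delta$. Integrating \eqref{incoming} from the front gives $|\theta-v_r|\les\delta M$. Consequently
\[
(\p_t+\p_r)\big(r(\theta+v_r)\big)=\theta-v_r+O(\delta M)=O(\delta M).
\]
Integrating up to $t=0$ shows that $M\les a$ for small $\delta$. So at $t=0$ and $r\ge1-\delta$ we have $|\theta-v_r|+|\phi|\les\delta a$, where $\phi=-\int_r^\infty v_r\,dr'$.

Apply Lemma \ref{lin} with $t_0=0$, $q_{\rm in}=1-\delta$ and $\alpha=Ca^{0.95}$, as in \eqref{interp}. By d'Alembert's formula, $r\theta^{\rm lin}$ at time $t_1$ is the function of $q$ given by
\[
\tfrac12(r\theta+rv_r+\phi)\big|_{t=0,\,r=q}.
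\]
Its supremum over $q\ge1-\delta$ is at least $a/2$, and its Lipschitz constant is $O(\alpha)$. By \eqref{linest} and \eqref{prof}, $|U_0|\ge a/3$ at some point with $q\ge q_0+a^{1/2}$. This contradicts Proposition \ref{silent}.

(ii) After scaling, use family (A) with $\ve=1$ and $u_0=0$. By \eqref{eps}, $D\les\alpha^2\log t_1$. So \eqref{balance} gives $[\psi]=O(a^{1.8})$. But $\psi_0$ has one sign. For $\omega=\omega_0$, the ball in \eqref{box} gives $|[\psi]|\ges d^4a=a^{1.4}$, a contradiction.

(iii) Let $a=\sup|\Phi(0)|\le\alpha_0$. By interpolation, $\|\Phi(0)\|_{C^{40}}\les a^{0.9}$. Hence $|\Phi(0)|\ge a/2$ on a ball of radius $\ges a^{0.1}$, and $\|\Phi(0)\|_{L^2}\ges a^{1.15}$. Define $F$ by \eqref{tau} with $f=(\varrho+\omega\cdot v)|_{t=0}$. Since $v$ is a gradient, the energy identity for the radiation field gives $\|F\|_{L^2}\approx\|\Phi(0)\|_{L^2}$. As $F$ is supported in $|q|\le1$,
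\[
\max(-\p_qF)\ge\tfrac12\sup|F|\ges a^{1.15}.
\]
By local theory, $W(20)$ differs from the linear solution by $O(a^{1.8})$ in $C^{30}$. Lemma \ref{lin}, with $t_0=20$ and $q_{\rm in}=-5$, gives $U_0=F+O(a^{1.7})$ in $C^1$. Thus $K(q_0+a^2)\ge a^2$, and Proposition \ref{compression} gives a contradiction. All constants here depend only on $\gamma$. \qed

\subsection{The upper bound in Theorem \ref{small}}
Put $a=\ve^j$. For small $\ve$ the solution exists for $t\le20$, and particles move by $O(\ve)$ during that time. So at $t=20$ the flow is isentropic and irrotational for $r\ge15$. We expand in $\ve$, using
\[
\p_t\varrho+v\cdot\nabla\varrho+\dv v=0,\qquad \p_tv+v\cdot\nabla v+\frac{\gamma p}\rho\nabla\varrho=0 .
\]

If $j=1$, the first order term $(\varrho_1,v_1)$ solves $\mathcal L(\varrho_1,v_1)=0$. So $\varrho_1$ has radiation field $F$. It is nonzero because the free wave $\varrho_1$ is nonzero.

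If $j=2$, then $\varrho_1=0$ and $v_1=v_0$. The second order term solves
\[
\mathcal L(\varrho_2,v_2)=(0,-v_0\cdot\nabla v_0)
\]
with zero data. So $\p_t\varrho_2$ is the free wave with data $(0,\p_i\p_l(v_0^iv_0^l))$, whose radiation field is $-\p_qF$. Integrating in $t$ from the front gives $r\varrho_2=F+O(1/t)$, with derivatives, for bounded $q$. Here $F\not\equiv0$ because $f\ge0$ and $f\not\equiv0$.

In both cases $F$ is supported in $|q|\le1$, so $0<\tau_*<\infty$. At $t=20$ and $q\ge-5$ we have $W=a(\varrho_j,v_j)+o(a)$ in every $C^N$. The pair $(\varrho_j,v_j)$ solves the homogeneous linear system for $r>1$. Lemma \ref{lin}, with $t_0=20$ and $q_{\rm in}=-5$, therefore gives
\begin{equation}\label{U0F}
U_0=aF+o(a)\quad\text{in }C^1,\qquad K(q_0+a^2)=\frac{a+o(a)}{\tau_*}.
\end{equation}
By Proposition \ref{compression}, $\log T_\ve\le\log t_1+(1+\nu+o(1))\tau_*/a$ for every $\nu\in(0,1)$. This proves the upper bound.

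\subsection{Shock formation}\label{shock}
We use the following consequence of \cite[Theorem 17.1]{CM}; compare \cite[Proposition 4.2]{KWYY}.

\smallskip
\emph{Take irrotational isentropic data on $\{t=20,\ r\ge17\}$, constant for $r\ge21$, of small size $O(a)$ in a sufficiently high $C^N$ norm. Let $\mathcal H$ be the outgoing sound cone issuing from the sphere $r=17$. There is $T^e\le\infty$ such that the solution is smooth in the region $D^+$ outside $\mathcal H$ with $20\le t<T^e$, and $|\Phi|\les a/t$ there. If $T^e<\infty$, then a shock forms: the inverse density $\mu$ of the outgoing sound cones satisfies $\inf\mu\to0$ as $t\to T^e$.}
\smallskip

Along the generators of the cones, $\frac d{dt}\log\mu=O(|\nabla\Phi|)$; see \cite[Section 3]{KWYY}. So $T^e<\infty$ forces $\nabla\Phi$ to be unbounded in $D^+$.

We apply this to our solution at $t=20$. At the points of a time slice of $\mathcal H$ where $q$ is largest or smallest, the normal is radial. So these extreme values of $q$ move with speed $O(|\Phi|)$. They start at $-3$, and move by $O(a\log t_1)=o(1)$ up to time $t_1$.

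Fix a small $\nu>0$. By \eqref{U0F}, Lemma \ref{approx} applies with $q_1=-4$, $\eta=a^2$ and $\bar\tau=(1-\nu)\tau_*/a$. For $y\le-1$ we have $U_0=o(a)$, so $X=y+o(1)$. Thus $\G$ contains $\{q\ge-\frac72\}$ at each of its times, and $|\Phi|=o(a/t)$ for $-\frac72\le q\le-2$. It follows that $\mathcal H$ stays in $|q+3|=o(1)$ for $\tau\le\bar\tau$. This part of $D^+$ lies in $\X\cup\G$, where $\nabla\Phi$ is bounded. Hence $T^e>t_1e^{\bar\tau}$.

Now suppose that $T^e>t_1\exp((1+2\nu)\tau_*/a)$. During the additional interval, of length $3\nu\tau_*/a$ in $\tau$, the bound $|\Phi|\les a/t$ lets $\mathcal H$ move by only $O(\nu)$. So $\mathcal H$ stays in $q<-2$.

The profile \eqref{prof} remains valid with $q_0=-\frac32$. For $\tau\le\bar\tau$ the map $y\mapsto X$ is increasing, so $X\ge-\frac32-o(1)$ for $y\ge q_0$. Afterwards $X$ moves by $O(\nu)$. Hence $q_-\ge-2$. The bound \eqref{E} holds on $q\ge-2$ because $|\Phi|\les a/t$. So the flow survives until $(1+2\nu)\tau_*/a$. This contradicts Proposition \ref{compression} and \eqref{U0F}.

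Since $\nu$ is arbitrary, $T^e<\infty$ for small $\ve$, and $a\log T^e\to\tau_*$. The proof of Theorem \ref{small} is complete. \qed

\end{document}
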